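# The Hausdorff dimension of the graph of a Hölder lacunary series

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the Hausdorff dimension of the graph of every Hölder continuous Hadamard lacunary trigonometric series. The frequencies, amplitudes and phases are otherwise arbitrary. The dimension equals the lower box dimension and is given by an explicit formula. The proof uses entropy growth under convolution, as in the work of Bárány, Hochman and Rapaport on self-affine measures. An extremal argument over all lacunary polynomials replaces self-affinity.

## 1. Introduction

Consider

$$f(x)=\sum_{k\ge1}a_k\cos(b_kx+\theta_k),\qquad a_k\ge0,\quad b_1>0,\quad b_{k+1}\ge qb_k,\quad q>1. \tag{1.1}$$

The frequencies $b_k$ and phases $\theta_k$ are real. The study of the Hausdorff dimension of graphs of such series goes back to Besicovitch and Ursell [BU], who used a sawtooth in place of the cosine. The dimension has been determined in two regimes.

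**Rapidly growing frequencies.** After [BU] and Carvalho [Ca], Barański [Ba] found the dimension when $b_{k+1}/b_k\to\infty$ and $a_{k+1}/a_k\to0$.

**Geometric frequencies and amplitudes.** For $b_k=b^k$ and $a_k=b^{-\nu k}$, with $0<\nu<1$, Mandelbrot conjectured the value $2-\nu$. Mauldin and Williams [MW] proved the lower bound $2-\nu-C/\log b$ for large $b$, and Hunt [Hu] proved the formula for random phases. For integer $b$ and zero phases it was proved by Barański, Bárány and Romanowska [BBR] for a range of $\nu$, and by Shen [Sh] for all $\nu$. For integer $b$, Ren and Shen [RS] treated analytic periodic functions in place of the cosine, and Li, Pan, Tong and Xu [LPTX] treated $C^r$ functions, $r>1$. Recently Iuzhakov proved the formula for the cosine with real $b>1$ and arbitrary phases (as reported in [Li, §1]), and Liu [Li] extended the Ren–Shen theorem to all real $b>1$.

The exact results in the second regime use the scaling $x\mapsto bx$ or randomness. To my knowledge, the dimension was not known for general frequencies, even for $\sum b_k^{-\nu}\cos(b_kx)$ with arbitrary ratios $b_{k+1}/b_k\in[2,3]$. We settle the general Hölder case.

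**Theorem A.** *Let $f\not\equiv0$ be as in (1.1), and suppose that $a_k=O(b_k^{-\eta})$ for some $\eta>0$. Put*

$$\omega(r)=\sup_k a_k\min(1,b_kr),\qquad \chi=\limsup_{r\to0}\frac{\log\omega(r)}{\log r}.$$

*Then the graph $\Gamma$ of $f$ over any compact interval of positive length satisfies*

$$\dim_H\Gamma=\underline{\dim}_B\,\Gamma=2-\chi .$$

The condition on $a_k$ is the usual criterion for Hölder continuity of a lacunary series.

**Corollary.** *Let $0<\nu<1$, let $(b_k)$ be any sequence as in (1.1), and put $\varrho=\limsup\log b_{k+1}/\log b_k\in[1,\infty]$. For all phases, the graph of $\sum b_k^{-\nu}\cos(b_kx+\theta_k)$ has Hausdorff dimension*

$$1+\frac{1-\nu}{1-\nu+\nu\varrho}.$$

*In particular, the dimension is $2-\nu$ whenever the ratios $b_{k+1}/b_k$ are bounded.*

Indeed, $\omega(r)=\max(b_k^{1-\nu}r,b_{k+1}^{-\nu})$ for $1/b_{k+1}\le r\le1/b_k$, and $\log\omega(r)/\log r$ is largest when the two terms agree.

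Theorem A concerns cosine series. It does not contain the results quoted above for other periodic functions, or the non-Hölder cases of [Ba].

**Method.** The main idea of [BHR] is to replace small pieces of a nonlinear convolution by true convolutions on the line. Entropy porosity and Hochman's inverse theorem [Ho] then force entropy growth. Ren and Shen [RS] brought this idea to Weierstrass functions.

We have no dynamics to supply porosity. Instead we take a lacunary polynomial $F$ whose values have nearly minimal entropy, after a penalty for the number of horizontal scales used. Minimality gives porosity. If $\tau$ is an almost period, then $F(x+\tau)=F(x)+u(x)$ is locally a convolution, and there is no entropy growth. So $u(x)$ is nearly a function of $F(x)$. Since $u$ is again lacunary, it must also be nearly minimal. This yields a sublevel estimate for $u$, and a count of almost periods shows that the minimal entropy is full. A related passage to a smoother series occurs in Liu's treatment of certain algebraic bases [Li].

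## 2. Notation and tools

Logarithms and entropies are in base 2. Fix $q>1$. Let $\mathcal L$ be the class of nonzero *finite* sums $F$ of the form (1.1) with $b_1\ge1$. For integers $i\ge0$ put

$$\sigma_F(i)^2=\sum_k a_k^2\min(1,2^{-i}b_k)^2,\qquad v_F(i)=-\log\sigma_F(i).$$

We often omit the subscript $F$. For $i\le j$ we have $0\le v(j)-v(i)\le j-i$. A *window* is an interval $[i,j]$ with integer endpoints $0\le i\le j$. A *level-$i$ interval* is a dyadic interval of length $2^{-i}$.

For a real random variable $Z$ and real $s$, write $Z_s=\lfloor2^{\lfloor s\rfloor}Z\rfloor$. Let $X$ be uniform on $[0,1)$, let $Y=F(X)$, and put

$$h_F(i,j)=H(Y_{v(j)}\mid X_i).$$

Theorem A will follow from this uniform estimate.

**Theorem B.** *For every $\varepsilon>0$ there is $C=C(q,\varepsilon)$ such that, for all $F\in\mathcal L$ and all windows $[i,j]$,*

$$h_F(i,j)\ge v_F(j)-v_F(i)-\varepsilon(j-i)-C.$$

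We use two elementary entropy facts freely. First, $H(Z_t\mid Z_s)\le t-s+1$ for $t\ge s$. Second, if $\mathbb E|Z-Z'|=O(2^{-s})$, then $H(Z_s\mid Z'_s)=O(1)$, because $Z_s-Z'_s$ is an integer variable with bounded first moment.

We also use the standard Bessel inequality. If a multiset of real frequencies has boundedly many points in each unit interval, then

$$\int_J\Big|\sum_\lambda c_\lambda e^{\mathrm i\lambda x}\Big|^2dx\le C\sum_\lambda|c_\lambda|^2\qquad(|J|\le1).$$

It gives $\|F(\cdot+t)-F\|_{L^2[0,1]}\le C\sigma(i)$ for $|t|\le2^{-i}$. Hence

$$\|Y-\mathbb E[Y\mid X_i]\|_2\le C\sigma(i),\qquad H(Y_s\mid X_i)\le(s-v(i))^++C_0, \tag{2.1}$$

where $C$ and $C_0\ge1$ depend only on $q$.

If all frequencies of $F$ are at least $2^l$, then $F(x_0+2^{-l}\,\cdot)\in\mathcal L$. In that case, any estimate valid throughout $\mathcal L$ holds for $F$ conditionally on each level-$l$ interval, at levels $\ge l$. We call this *rescaling*.

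We quote two theorems.

**Turán–Nazarov inequality** [Na]. If $Q=\sum_{r=1}^Nc_re^{\mathrm i\lambda_rx}$ with $\lambda_r$ real, and $E$ is a subset of positive measure of an interval $J$, then
$$\sup_J|Q|\le(C|J|/|E|)^{N-1}\sup_E|Q|,$$
with $C$ absolute.

**Inverse theorem** ([Ho, Theorem 2.8], in a weakened form of [BHR, Theorem 4.1]). Let $0<\beta<1$, $0<\varepsilon<1-\beta$ and $m\ge1$. There is $\delta\in(0,1)$ such that the following holds for all large $K$ and all integers $n$. Let $Z,Z'$ be independent, each supported in a level-$n$ interval. Let $\mathcal H_r$ be the random variable giving the entropy of $Z_{r+m}$ under its conditional law given $Z_r$. Suppose that $Z$ is *porous*, meaning

$$\frac1K\sum_{r=n}^{n+K-1}\mathbb P(\mathcal H_r>\beta m)\le\frac{\varepsilon}{10},$$

and that $H(Z'_{n+K})>\varepsilon K$. Then $H((Z+Z')_{n+K})\ge H(Z_{n+K})+\delta K$.

We need one more preliminary. For integer frequencies it follows from [Na]. The proof below adapts ideas of Zygmund and Nazarov to real frequencies.

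**Lemma 1.** *Let $\mu(t)$ be the supremum of $|\{x\in[0,1]:|G(x)|\le t\}|$ over $G\in\mathcal L$ with $\sum a_k^2=1$. Then $\mu(t)\to0$ as $t\to0$.*

*Proof.* We first note:

$(*)$ If $Q$ is a sum of at most $N$ exponentials with real frequencies, and one frequency $\lambda$ is at distance at least $\delta$ from the others, then its coefficient has modulus at most $C(N,\delta)\|Q\|_{L^2[0,1]}$.

To see this, for each other frequency $\lambda'$ choose $y\in[0,1/(2N)]$ with $|e^{\mathrm i\lambda y}-e^{\mathrm i\lambda'y}|\ge c(N,\delta)$. Remove $\lambda'$ by the operator $Q\mapsto Q(\cdot+y)-e^{\mathrm i\lambda'y}Q$. At the end take the norm on $[0,1/2]$.

Suppose that $\mu(t)\to\mu_0>0$. Choose normalized $G_n$ and $t_n\to0$ such that $E_n=\{x\in[0,1]:|G_n|\le t_n\}$ has measure tending to $\mu_0$.

*Step 1: a subspace of bounded codimension.* For distinct $\lambda,\lambda'\in\{\pm b_k\}$, the difference $|\lambda-\lambda'|$ is comparable to $\max(|\lambda|,|\lambda'|)$. So the multiset of these differences has boundedly many points in each unit interval. By the dual Bessel inequality, for $E\subset[0,1]$ the off-diagonal part of the Hermitian form $\int_E|\sum c_\lambda e^{\mathrm i\lambda x}|^2$ has Hilbert–Schmidt norm at most $C$. Hence there is $d=d(q,\mu_0)\ge1$ such that, whenever $|E|\ge\mu_0/2$, this form is at least $(\mu_0/4)\sum|c_\lambda|^2$ on a subspace of codimension at most $d$.

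*Step 2: translates are nearly dependent.* Put $\epsilon=\mu_0/(10(d+1))$, and fix $t$ with $\mu(t)\le\mu_0+\epsilon$. Fix $s\in(0,\epsilon)$, small in terms of $t$ and $\epsilon$. Choose $i_n$ with $s/2\le\sigma_{G_n}(i_n)\le s$, and put $\rho_n=2^{-i_n}\le s$.

Let $0\le y\le\rho_n$, with $n$ large. If $x\in E_n$ and $x+y\notin E_n$, then one of the following holds:

- $x+y>1$;
- $|G_n(x+y)-G_n(x)|>t/2$;
- $x+y\in[0,1]\setminus E_n$ and $|G_n(x+y)|\le t$.

Each possibility has measure at most $\epsilon+o(1)$. So for any $y_0,\dots,y_d\in[0,\rho_n]$, the set of $x\in E_n$ with all $x+y_r\in E_n$ has measure at least $\mu_0/2$. By Step 1, there is a unit vector $w\in\mathbb C^{d+1}$ for which the coefficients of $\sum w_rG_n(\cdot+y_r)$ have $\ell^2$ norm $O(t_n)$.

*Step 3: few frequencies matter.* Let $\xi_n$ be the probability measure with mass $a_k^2/2$ at each of $\pm\rho_nb_k$. By Step 2, the Gram determinant of the functions $\lambda\mapsto e^{\mathrm i\lambda z_r}$ in $L^2(\xi_n)$ tends to zero, uniformly in $z\in[0,1]^{d+1}$. By the Cauchy–Binet formula, its integral over $z$ is

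$$\frac1{(d+1)!}\iint|\det(e^{\mathrm i\lambda_rz_{r'}})|^2\,dz\,d\xi_n^{\otimes(d+1)}=\int\mathrm{Gr}(\lambda_0,\dots,\lambda_d)\,d\xi_n^{\otimes(d+1)}.$$

Here $\mathrm{Gr}$ is the Gram determinant of the functions $e^{\mathrm i\lambda_rz}$ in $L^2[0,1]$. By $(*)$, it is bounded below on $\delta$-separated tuples, for each $\delta>0$.

Distinct atoms of $\xi_n$ outside $(-\delta,\delta)$ are $c\delta$-separated. Therefore the $d$ heaviest of them carry all but $o(1)$ of the mass outside $(-\delta,\delta)$. Letting $\delta\to0$ slowly, we find subsums $Q_n$ of $G_n$, with at most $d$ cosines, such that $\sigma_{G_n-Q_n}(i_n)\to0$. In particular, $Q_n$ has a term with $a_k\min(1,\rho_nb_k)\ge s/(4\sqrt d)$.

By (2.1), $G_n-Q_n$ is within $o(1)$ in $L^2$ of a function equal to a constant $y_J$ on each level-$i_n$ interval $J$. By $(*)$, $\sup_J|Q_n+y_J|$ is bounded below, uniformly in $n$ and $J$. The Turán–Nazarov inequality now gives $|E_n|\to0$, a contradiction. ∎

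## 3. The extremal problem

The chain rule and (2.1) give

$$h(i,l)\ge h(i,j)+h(j,l)-C_0\qquad(i\le j\le l).$$

Fix $0<\kappa<1$. For $\alpha\in[0,1]$ put

$$p_F(i,j)=\alpha\big(v(j)-v(i)\big)-\kappa(j-i),\qquad\Delta_F(i,j)=h_F(i,j)-p_F(i,j).$$

Let $d_\alpha(L)$ be the infimum of $\Delta_F(i,i+L)$ over all $F$ and $i$. The sequence $d_\alpha(L)-C_0$ is superadditive, so

$$\ell(\alpha):=\lim_{L\to\infty}\frac{d_\alpha(L)}L=\sup_{L\ge1}\frac{d_\alpha(L)-C_0}L .$$

The function $\ell$ is 1-Lipschitz, and $\ell(0)\ge\kappa$. If $\ell(1)\ge0$, then Theorem B holds with $\varepsilon=2\kappa$.

**In Sections 3–5 we assume $\ell(1)<0$ and derive a contradiction.** Fix $\alpha\in(0,1)$ with $\ell(\alpha)=0$. In these sections, unspecified constants $c,C>0$ depend only on $q,\kappa,\alpha$.

Since $\ell(\alpha)=0$, there is a concave nondecreasing function $e(L)=o(L)$, with $e\ge C_0$, such that

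$$d_\alpha(L)\le C_0,\qquad\Delta_F(i,j)\ge C_0-e(j-i) \tag{3.1}$$

for all $L,F,i,j$. If windows $W_t$ tile $[i,j]$, then superadditivity and (3.1) give

$$\sum_t\Delta(W_t)^+\le\Delta(i,j)+\sum_te(|W_t|). \tag{3.2}$$

Call a sequence of triples $(F,i,j)$ *critical* if $L=j-i\to\infty$ and $\Delta_F(i,j)=o(L)$. We suppress the index of the sequence. By (3.1) and (3.2), in a critical sequence $\Delta=o(L)$ uniformly over all subwindows.

**Lemma 2.** *There are an integer $K_0$ and $\vartheta\in(0,1)$, with $e(K_0)\le\kappa K_0/20$, such that for all $F\in\mathcal L$ and all $l$,*

$$v(l+K_0)-v(l)\ge K_0-\vartheta\quad\Longrightarrow\quad\Delta(l,l+K_0)\ge\kappa K_0.$$

*Proof.* Write $K=K_0$ and $\sigma=\sigma(l)$. It suffices to show $h(l,l+K)\ge\alpha K$. Split $F=F_0+F_1$, where $F_0$ contains the frequencies at most $2^{l+1}$. The hypothesis says

$$\sum a_k^2\big[\min(2^K,2^{-l}b_k)^2-\min(1,2^{-l}b_k)^2\big]\le(4^\vartheta-1)\sigma^2 .$$

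The bracket is nonnegative, and is at least 3 for the terms of $F_1$. If $\vartheta$ is small in terms of $K$, then $\sigma_{F_1}(l)\le2^{-K}\sigma\le\sigma(l+K)$. So replacing $Y$ by $F_0(X)$ changes $H(Y_{v(l+K)}\mid X_l)$ by at most $C$.

The coefficients of $F_0'\in\mathcal L$ have $\ell^2$ norm $S\ge2^l\sigma/2$. By Cauchy–Schwarz, $|F_0''|\le C2^lS$. Use Lemma 1 to fix $t$ with $\mu(t)\le(1-\alpha)/2$, and then fix $m$ with $C2^{-m}\le t/2$. On a proportion at least $(1+\alpha)/2$ of the level-$(l+m)$ intervals, $|F_0'|\ge tS/2$ throughout. On such an interval, each value of $F_0(X)_{v(l+K)}$ has conditional probability at most $C2^{m-K}/t$. Thus

$$h(l,l+K)\ge\tfrac{1+\alpha}2K-C(t,m).$$

Choose $K$ large, and then $\vartheta$ small. ∎

Call a level $l$ *linear* if it satisfies the hypothesis of Lemma 2. Applying (3.2) to each residue class modulo $K_0$ gives

$$\#\{\text{linear levels in }[i,j]\}\le\frac{j-i}{20}+\frac{\Delta(i,j)}\kappa+C. \tag{3.3}$$

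The nondecreasing function $l-v(l)$ increases by more than $\vartheta$ across $[l,l+K_0]$ when $l$ is not linear. With $\gamma=\vartheta/(2K_0)$, we obtain the upper bound in

$$\kappa(j-i)-\Delta(i,j)\le v(j)-v(i)\le(1-\gamma)(j-i)+C\big(\Delta(i,j)^++1\big). \tag{3.4}$$

The lower bound follows from $h\ge0$ and $\alpha<1$.

The next lemma shows that a nearly extremal polynomial has small sublevel sets on *every* interval.

**Lemma 3.** *There is $c_*\in(0,1)$ such that the following holds for large $L=j-i$. If $G\in\mathcal L$ and $\Delta_G(i,j)\le c_*L$, then every level-$i$ interval $J$ satisfies*

$$|\{x\in J:|G(x)|\le2^{c_*L}\sigma_G(j)\}|\le2^{-c_*L}|J|.$$

*Proof.* All quantities refer to $G$. We may assume $\Delta(i,j)\le\kappa L/100$. Fix $B$ with $e(m)\le\kappa m/100+B$ for all $m$. Call $l\in[i,j)$ *steady* if

$$v(l+m)-v(l)\ge\kappa m/2-2B\qquad(0\le m\le j-l).$$

By (3.4), an unsteady level $l$ begins a window with $\Delta(l,l+m)\ge\kappa m/2+2B$. Cover the unsteady levels greedily from the left by $n$ such windows with disjoint interiors, of total length $S$. Applying (3.2) to these windows and the gaps between them gives

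$$\kappa S/2+2Bn\le\kappa L/50+(2n+1)B.$$

So $S\le L/25+C$. Together with (3.3), this shows that at least $L/3$ levels in $[i,i+L/2]$ are steady and not linear.

Fix such a level $l$. Let $P$ be the part of $G$ with frequencies at most $2^j$. Each octave contains boundedly many frequencies, so steadiness gives, for $0\le m\le j-l$,

$$\sum_{b_k>2^{l+m}}a_k^2\le C2^{-\kappa m}\sigma(l)^2,\qquad\sum_{2^{l+m}<b_k\le2^j}a_k\le C2^{-\kappa m/2}\sigma(l). \tag{3.5}$$

Since $l$ is not linear,

$$4^\vartheta\sigma(l)^2<4^{K_0}\sigma(l+K_0)^2\le\sigma(l)^2+4^{K_0}\sum_{b_k>2^l}a_k^2 .$$

By (3.5), $P$ therefore has a term with $2^l<b_k\le C2^l$ and $a_k\ge c\sigma(l)$.

Put $\tilde P(z)=P(2^{-l}z)/\sigma(l)$, and let $b\in(1,C]$ be the rescaled frequency of this term. Consider the second difference

$$\tilde P(z+\pi/b)-2\tilde P(z)+\tilde P(z-\pi/b).$$

Its coefficients have $\ell^1$ norm at most $C$. The coefficient at $b$ has modulus at least $c$, and all other frequencies are at distance at least $c$ from $b$. Averaging against $e^{-\mathrm ibz}$ shows that every interval of a sufficiently large constant length contains a point $z_0$ with $|\tilde P(z_0)|\ge c$.

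The part of $\tilde P$ with frequencies at most 1 has second derivative bounded by $C$. The rest has a uniform modulus of continuity, by (3.5). On one side of $z_0$, the linear Taylor term of the first part is zero or has the sign of $\tilde P(z_0)$. On that side, $|\tilde P|\ge c/2$ on an interval of length bounded below.

Hence there is a constant integer $R$ such that every level-$(l-R)$ interval contains a level-$(l+R)$ interval on which

$$|P|\ge c\sigma(l)\ge c'2^{\kappa L/4}\sigma(j).$$

We can choose at least $L/(7R)$ such levels $l\ge i+R$ at mutual distance at least $2R$. So the set $\{|P|<c'2^{\kappa L/4}\sigma(j)\}$ has relative measure at most $(1-4^{-R})^{L/(7R)}$ in $J$.

Finally, $G-P$ has mean square at most $C\sigma(j)^2$ on $J$, by Bessel's inequality. Its modulus exceeds $2^{\kappa L/5}\sigma(j)$ on a set of relative measure at most $C2^{-2\kappa L/5}$. Take $c_*$ small. ∎

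## 4. Porosity and entropy growth

We first extend the lower bound (3.1) to arbitrary events. For a function $0\le w\le1$ of $X$, let $H_w$ denote $\mathbb Ew$ times the entropy computed under the probability density $w/\mathbb Ew$. For an event $A$, put $H_A=H_{1_A}$. Concavity and almost convexity of conditional entropy give

$$H_w+H_{w'}\le H_{w+w'}\le H_w+H_{w'}+1\qquad(w+w'\le1).$$

In particular $H_w\le H$. Suppose that $V$ takes at most $2^B$ values on each atom of a partition $\mathcal G$. Comparison with $\min(w,w')$ gives

$$|H_w(V\mid\mathcal G)-H_{w'}(V\mid\mathcal G)|\le B\|w-w'\|_1+1. \tag{4.1}$$

**Lemma 4.** *For every $\varepsilon>0$ there is $C_\varepsilon$ such that, for all $F\in\mathcal L$, all windows $[i,j]$ and all events $A$ determined by $X$,*

$$H_A(Y_{v(j)}\mid Y_{v(i)},X_i)\ge\mathbb P(A)\,p(i,j)-\varepsilon(j-i)-C_\varepsilon\big(\Delta(i,j)^++1\big).$$

*Proof.* Take a large integer $B$ and a much larger multiple $S$ of $B$. Let $l$ run over $i+B\mathbb Z$ with $i+S\le l\le j-B$. By the chain rule, the left side is at least

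$$\sum_lH_A(Y_{v(l+B)}\mid Y_{v(l)},X_l).$$

Call $l$ *regular* if $v(l)-v(l-S)\le S-B$. For regular $l$, let $G$ be the part of $F$ with frequencies at least $2^{l-S}$. For $l'\ge l$,

$$\sigma_{F-G}(l')\le2^{-(l'-l+S)}\sigma(l-S)\le2^{-B}\sigma(l').$$

Thus $|v_G-v|\le1$ at $l$ and at $l+B$, and $\sigma_{F-G}(l)\le\sigma(l+B)$. By (2.1), given $X_l$, each of the variables

$$Y_{v(l+B)},\qquad G(X)_{v_G(l+B)},\qquad V=\big(\mathbb E[G(X)\mid X_{l+B}]\big)_{v(l+B)}$$

determines the other two up to entropy $C$.

Put $w=\mathbb P(A\mid X_{l+B})$ and $w'=\mathbb P(A\mid X_{l-S})$. Since $V$ is a function of $X_{l+B}$, (4.1) gives

$$\begin{aligned}
H_A(Y_{v(l+B)}\mid Y_{v(l)},X_l)&\ge H_w(V\mid X_l)-C\\
&\ge H_{w'}\big(G(X)_{v_G(l+B)}\mid X_l\big)-B\|w-w'\|_1-C\\
&\ge\mathbb P(A)\,p(l,l+B)-e(B)-B\|w-w'\|_1-C .
\end{aligned}$$

The last line is (3.1) for $G$, rescaled to each level-$(l-S)$ interval. Orthogonality of martingale increments gives $\sum_l\|w-w'\|_2^2\le S/B+1$. Also $B\|w-w'\|_1\le1+B^2\|w-w'\|_2^2$. So the total error from regular $l$ is at most $(j-i)(e(B)+C)/B+C(B,S)$.

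If $l$ is not regular and $S$ is large, then (3.4) gives $\Delta(l-S,l)\ge cS$. Apply (3.2) to the $S/B$ relevant residue classes modulo $S$. This gives

$$B\cdot\#\{\text{irregular }l\}\le C\Big(\Delta(i,j)^++\Big(\frac{j-i}S+2\Big)e(S)\Big).$$

The function $p$ is additive, and $|p(W)|\le|W|$. So this bounds the loss from omitting the irregular blocks, and the two ends cost at most $S+B$. Choose $B$, and then $S$, large enough. ∎

Put $\beta=(1+\alpha)/2$. Given $m$, let $\mathcal H_n$ now denote the entropy of $Y_{n+m}$ under its conditional law given $(Y_n,X_i)$.

**Lemma 5 (porosity).** *For every $\varepsilon>0$ there is $m$ such that, along every critical sequence,*

$$\sum_{v(i)\le n\le v(j)}\mathbb P(\mathcal H_n>\beta m)\le\varepsilon L+o(L).$$

*Proof.* For an integer $n\in[v(i),v(j)]$, let $l_n$ be the least level $\ge i$ with $v(l_n)\ge n$. Then $\lfloor v(l_n)\rfloor=n$. For $n+m\le v(j)$, the window $W_n=[l_n,l_{n+m}]$ has length at least $m-1$, and $p(W_n)\le\alpha(m+1)$.

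Apply Lemma 4 on $W_n$, with a parameter $\varepsilon'$, to the event $A=\{\mathcal H_n\le\beta m\}$. Since $A$ is determined by $(Y_n,X_i)$, we have $\mathbb E[\mathcal H_n1_A]\ge H_A(Y_{n+m}\mid Y_n,X_{l_n})$. For large $m$ we obtain

$$\mathbb E\mathcal H_n\ge p(W_n)+\tfrac{1-\alpha}4\,m\,\mathbb P(\mathcal H_n>\beta m)-\varepsilon'|W_n|-C_{\varepsilon'}\big(\Delta(W_n)^++1\big).$$

Sum over a residue class modulo $m$. The windows tile some $[i',j']\subset[i,j]$. The left sides sum to $h(i,j')-h(i,i')=p(i',j')+o(L)$. By (3.2) and concavity of $e$,

$$\sum\big(\Delta(W_n)^++1\big)\le L\,\frac{e(m-1)+1}{m-1}+o(L).$$

So for large $m$, the sum of $\frac{1-\alpha}4m\,\mathbb P(\mathcal H_n>\beta m)$ over the class is at most $2\varepsilon'L+o(L)$. Sum over the $m$ classes, and take $\varepsilon'=(1-\alpha)\varepsilon/8$. ∎

The next proposition is our version of the convolution step of [BHR]. It says that a slowly varying perturbation which creates no entropy is nearly determined by $Y$ and $X_i$.

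**Proposition 6.** *For every $\varepsilon>0$ there is $D$ with the following property. Let $(F,i,j)$ be a critical sequence and $L=j-i$. For each term, let $U$ be a bounded random variable, and let $R$ be a finite-valued variable that is conditionally independent of $X$ given $X_i$. Suppose that:*

*(a) for $i+o(L)\le l\le j$, there is a function $\bar U$ of $(X_l,R)$ with $\mathbb E|U-\bar U|\le2^{-D}\sigma(l)$;*

*(b) $H(U_{v(i)}\mid X_i)=o(L)$;*

*(c) $H\big((Y+U)_{v(j)}\mid(Y+U)_{v(i)},X_i\big)\le p(i,j)+o(L)$.*

*Then $H(U_{v(j)}\mid Y_{v(j)},X_i)\le\varepsilon L+o(L)$.*

*Proof.* We may assume $\varepsilon<1-\beta$, and it suffices to prove the conclusion with $12\varepsilon$. Take $m$ from Lemma 5 with parameter $\varepsilon^2$, and $\delta$ from the inverse theorem. Take $K$ large, and then $D$ with $e(D)/D\le K^{-3}$.

Let $l$ run over $i+D\mathbb Z$ with $i\le l\le j-D$. Call $n\in K\mathbb Z$ *inner* if $v(l)\le n<n+K\le v(l+D)$ for some such $l$ at which (a) holds. There are at most $L/K$ inner $n$. The intervals $[n,n+K]$ with $n$ inner cover all of $[v(i),v(j)]$ except a set of length at most $KL/D+o(L)\le L/K+o(L)$.

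*Step 1: near independence.* For inner $n$, with its corresponding $l$, put $I_n=I(Y_{n+K};X_l\mid Y_n,X_i)$. For fixed $l$, the chain rule bounds the sum of the corresponding $I_n$ by

$$I(Y_{v(l+D)};X_l\mid Y_{v(l)},X_i)\le h(i,l+D)-h(i,l)-p(l,l+D)+e(D).$$

Here we used (2.1) and (3.1). Summing over $l$ and using criticality gives $\sum I_n\le L/K^3+o(L)$. Therefore

$$\sum K\sqrt{I_n}\le\sum(1+K^2I_n)\le2L/K+o(L). \tag{4.2}$$

*Step 2: passage to a convolution.* Fix an inner $n$, and take $\bar U$ from (a). Then $\mathbb E|U-\bar U|\le\sigma(l+D)\le2^{-n-K}$. The assumption on $R$ gives $I(Y_{n+K};\bar U\mid Y_n,X_i)\le I_n$.

Let $Y^*$ have the same conditional law as $Y$ given $(Y_n,X_i)$, and be conditionally independent of $\bar U$. By Pinsker's inequality, the laws of $(X_i,Y_{n+K},\bar U)$ and $(X_i,Y^*_{n+K},\bar U)$ are within $\sqrt{I_n}$ in total variation.

Put $\mathcal G=(X_i,Y_n,\bar U_n)$. Given $\mathcal G$, the sum $Y_{n+K}+\bar U_{n+K}$ takes at most $2^{K+1}$ values. Also $H((Y+U)_n\mid\mathcal G)\le C$. It follows that

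$$H\big((Y+U)_{n+K}\mid(Y+U)_n,X_i\big)\ge H\big((Y^*+\bar U)_{n+K}\mid\mathcal G\big)-2K\sqrt{I_n}-C. \tag{4.3}$$

*Step 3: entropy growth.* Given $\mathcal G$, the variables $Y^*$ and $\bar U$ are independent, and each lies in a level-$n$ interval. Let $\pi_n$ be the probability that the conditional law of $Y^*$ is not porous. Lemma 5 and Markov's inequality give $\sum K\pi_n\le10\varepsilon L+o(L)$.

Adding an independent variable lowers dyadic entropy by at most 1. By the inverse theorem, it raises the entropy by $\delta K$ on each atom of $\mathcal G$ where $Y^*$ is porous and $\bar U_{n+K}$ has entropy greater than $\varepsilon K$. Therefore

$$H\big((Y^*+\bar U)_{n+K}\mid\mathcal G\big)\ge H(Y_{n+K}\mid Y_n,X_i)+\delta\big[H(\bar U_{n+K}\mid\mathcal G)-\varepsilon K-\pi_nK\big]-C.$$

Moreover $H(\bar U_{n+K}\mid\mathcal G)\ge H(U_{n+K}\mid U_n,Y_{v(j)},X_i)-C$.

Insert these bounds in (4.3) and sum over inner $n$. Using (4.2), (b) and (c), we get

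$$p(i,j)\ge h(i,j)+\delta\big[H(U_{v(j)}\mid Y_{v(j)},X_i)-11\varepsilon L\big]-CL/K-o(L).$$

Since $h(i,j)=p(i,j)+o(L)$, it suffices to have chosen $K\ge C/(\delta\varepsilon)$. ∎

## 5. Proof of Theorem B

Let $\Lambda$ be a large integer, to be fixed below, and let $L\to\infty$. By (3.1), there are $F\in\mathcal L$ and a window of length $(\Lambda+3)L$ on which $\Delta_F\le C_0+1$. Write this window as $[i_0-L,j+L]$, where

$$i=i_0+\Lambda L,\qquad j=i+L.$$

In particular $i_0\ge L$. Every subwindow $[l,l']$ has $\Delta(l,l')=o(L)$. So (3.4) gives

$$\kappa(l'-l)-o(L)\le v(l')-v(l)\le(1-\gamma)(l'-l)+o(L). \tag{5.1}$$

### 5.1. A fixed translation

Let $2^{-i}\le|\tau|\le2^{-i_0}$, and put $u=F(\cdot+\tau)-F$. This polynomial has frequencies $b_k$ and amplitudes $a_k|e^{\mathrm ib_k\tau}-1|$. Define

$$g(l)=v_u(l)-v_F(l).$$

Claim 1 below shows that $u\ne0$. The function $g$ is 1-Lipschitz, and $g\ge-1$. We prove the following claims for an arbitrary sequence $\tau=\tau_L$, so they hold uniformly in $\tau$.

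**Claim 1.** *There is $l_0\in[i_0-L,i]$ with $g(l_0)=o(L)$.*

*Proof.* Let $2^{-l-1}<|\tau|\le2^{-l}$. By (5.1), we can choose an integer $t=o(L)$ such that $l_0=l-t$ satisfies

$$\sigma(l)\le\sigma(l_0)/2,\qquad2^{-t}\sigma(l-2t)\le\sigma(l_0)/2.$$

Then the frequencies in $[2^{l-2t},2^l]$ contribute at least half of $\sigma(l_0)^2$. For these frequencies, $|e^{\mathrm ib_k\tau}-1|\ge2^{-2t-2}$. Hence $g(l_0)\le2t+3$. ∎

**Claim 2.** *For every $\varepsilon>0$ there is $D'(\varepsilon)\ge1$, independent of $\Lambda$, with the following property. Let $[l,l']\subset[i_0-L,j+L]$ have length $N$ with $\liminf N/L>0$. Suppose that $g(l)=o(L)$ and that $g\ge D'(\varepsilon)$ on $[l,l']$. Then*

$$g(l')\le\varepsilon N/\kappa+o(L),\qquad\Delta_u(l,l')\le2\varepsilon N/\kappa+o(L).$$

*Proof.* Apply Proposition 6 on $[l,l']$, with $U=u(X)$ and $R$ constant. If $D'=D+C$, conditions (a) and (b) follow from (2.1).

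For (c), the variable $\tilde X=X+\tau\bmod1$ is uniform, and $\tilde X_l$ takes at most two values given $X_l$. Also $Y+U=F(\tilde X)$ outside an event of probability at most $2^{-L}$. So the entropy in (c) is at most $h(l,l')+O(1+N2^{-L})$, which proves (c).

The proposition gives

$$H(U_{v(l')}\mid X_l)\le p(l,l')+\varepsilon N+o(L). \tag{5.2}$$

Let $k$ be the last level in $[l,l']$ with $v_u(k)\le v(l')$. It exists by (5.1), because $g(l)=o(L)$. Since $g(l')>0$, we have $k<l'$ and $v_u(k)>v(l')-1$. Now apply (3.1) to $u\in\mathcal L$:

$$H(U_{v(l')}\mid X_l)\ge h_u(l,k)\ge p(l,l')+\kappa(l'-k)-o(L).$$

Comparing with (5.2), we get

$$g(l')\le v_u(l')-v_u(k)\le l'-k\le\varepsilon N/\kappa+o(L).$$

Finally, $h_u(l,l')\le H(U_{v(l')}\mid X_l)+g(l')+1$ and $p_u(l,l')\ge p(l,l')-o(L)$. With (5.2), these give the second bound. ∎

**Claim 3.** *We have $g=o(L)$ uniformly on $[i,j]$.*

*Proof.* Suppose that, along a subsequence, $g(l')\ge aL$ for some $l'\in[i,j]$ and a fixed $a>0$. Choose $\varepsilon<a\kappa/(\Lambda+3)$. Let $l$ be the last level in $[l_0,l']$ with

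$$g(l)\le\max\big(g(l_0),D'(\varepsilon)\big)+1.$$

Then $g(l)=o(L)$. Since $g$ is 1-Lipschitz, $l'-l\ge aL-o(L)$ and $g\ge D'(\varepsilon)$ on $[l,l']$. Claim 2 gives $g(l')<aL$ for large $L$, a contradiction. ∎

### 5.2. Almost periods

We now fix the constants. Put $\varepsilon=c_*\min(\kappa,\gamma)/10$. Take $D$ from Proposition 6 and $D'$ from Claim 2 for this $\varepsilon$. Let $\zeta>0$ be small in terms of $D$ and $D'$.

Divide the circle into $\lceil2\pi/\zeta\rceil$ equal arcs. The *colour* of a level-$i$ interval with left endpoint $x$ records which arc contains $e^{\mathrm ib_kx}$, for each $k$ with $2^{i-L}\le b_k\le2^{j+L}$. There are at most $2^{C_\zeta L}$ colours, with $C_\zeta$ independent of $\Lambda$. Fix $\Lambda$ with $\gamma\Lambda\ge2C_\zeta+4$.

Let $x\ne x'$ be the left endpoints of two level-$i$ intervals that have the same colour and lie in the same level-$i_0$ interval. Put $\tau=x'-x$. For $l\in[i,j]$ and large $L$, (5.1) gives

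$$\sigma_u(l)^2\le\zeta^2\sigma(l)^2+4\sigma(j+L)^2+4\cdot4^{-(l-i+L)}\sigma(i-L)^2\le4\zeta^2\sigma(l)^2. \tag{5.3}$$

So $g\ge D'$ on $[i,j]$. By Claims 2 and 3, for large $L$ we have $\Delta_u(i,j)\le c_*L$ and $\sigma(j)\le2^{o(L)}\sigma_u(j)$. Lemma 3 now gives, for $T$ uniform on $[0,2^{-i})$,

$$\mathbb P\big(F(x+T)_{v(j)}=F(x'+T)_{v(j)}\big)\le2^{-c_*L}. \tag{5.4}$$

### 5.3. A random translation

Write $X=2^{-i}X_i+T$. Divide the level-$i$ intervals of $[0,1)$ into classes according to the value of

$$Z=\Big(X_{i_0},\ \text{colour},\ \big(\mathbb E[Y\mid X_i]\big)_{v(i)}\Big).$$

By (2.1) and (5.1),

$$H(X_i\mid Z)\ge\Lambda L-C_\zeta L-(1-\gamma)\Lambda L-o(L)\ge\gamma\Lambda L/2.$$

The left side is the expected logarithm of the size of the class of $X_i$. Every class has at most $2^{\Lambda L}$ elements. Hence, with probability at least $\gamma/4$, the class has at least $2^{\gamma\Lambda L/4}\ge2^L$ elements.

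Given $X$, choose $R$ uniformly from the class of $X_i$. Put

$$X'=2^{-i}R+T,\qquad Y'=F(X'),\qquad U=Y'-Y.$$

Then $X'$ is uniform, $X'_{i_0}=X_{i_0}$, and $R$ is conditionally independent of $X$ given $X_i$. We check the hypotheses of Proposition 6 on $[i,j]$.

**(a)** Split $F=F_0+F_1$, where $F_0$ contains the frequencies below $2^i$. Condition on $(X_i,R)$ and rescale. By (2.1) and (5.3), $F_1(X')-F_1(X)$ is within $C\zeta\sigma(l)$ in $L^1$ of a function of $(X_l,R)$. By (2.1) and (5.1), each of $F_0(X)$ and $F_0(X')$ is within

$$C2^{-(l-i)}\sigma(i)\le2^{-\gamma(l-i)+o(L)}\sigma(l)$$

of such a function. Since $\zeta$ is small, (a) holds.

**(b)** The means of $F$ on two intervals of one class differ by at most $2\sigma(i)$. So $\mathbb E|U|\le C\sigma(i)$ by (2.1), and (b) holds.

**(c)** Since $X_i$ determines $X'_{i_0}$,

$$H(Y'_{v(j)}\mid Y'_{v(i)},X_i)\le H(Y'_{v(j)}\mid Y'_{v(i)},X'_{i_0})=h(i_0,j)-h(i_0,i)=p(i,j)+o(L).$$

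Proposition 6 therefore gives

$$H(Y'_{v(j)}\mid X)\le\varepsilon L+o(L).$$

On the other hand, fix a class with at least $2^L$ elements. Two independent choices of $R$ in this class, with a common $T$, give the same value of $Y'_{v(j)}$ with probability at most $2^{-L}+2^{-c_*L}$, by (5.4). Entropy is at least minus the logarithm of the collision probability. Jensen's inequality in $T$ then gives

$$H(Y'_{v(j)}\mid X)\ge\frac\gamma4(c_*L-1).$$

Since $\varepsilon\le\gamma c_*/10$, this is a contradiction for large $L$. So $\ell(1)\ge0$ for every $\kappa\in(0,1)$, and Theorem B is proved. ∎

## 6. Proof of Theorem A

An affine change of variable preserves the hypotheses and $\chi$. So we may assume that the interval is $[0,1]$. We may also assume $\eta<1$. Then $f$ is $\eta$-Hölder. Constants may now depend on $f$. Since $\omega(r)\ge cr$ for $r\le1$, we have $\chi\le1$.

**Upper bound.** There are $O(\log(1/r))$ frequencies below $r^{-1/\eta}$, and the remaining amplitudes sum to $O(r)$. So $f$ oscillates by $O(\omega(r)\log(1/r))$ on intervals of length $r$. Thus $\Gamma$ is covered by $O(r^{-2}\omega(r)\log(1/r))$ squares of side $r$, and $\underline{\dim}_B\,\Gamma\le2-\chi$.

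**Lower bound.** As $\dim_H\Gamma\ge1$, we may assume $\chi<1$. Fix $1<s<2-\chi$, and choose $\varepsilon>0$ with $s+\chi+5\varepsilon<2$.

*Claim.* Suppose that the graph of $f$ over a Borel set $A\subset[0,1)$ meets at most $2^{(s+\varepsilon)j}$ dyadic squares of side $2^{-j}$. Then $|A\cap J|\le o(1)|J|$ as $j\to\infty$, uniformly in $A$ and in the intervals $J$ of level $l=\lfloor\varepsilon j\rfloor$.

To prove this, let $F$ be the part of $f$ with frequencies in $[2^l,2^{j/\eta}]$. On level-$j$ intervals, $f-F$ oscillates by $O(2^{l-j})$. Each omitted term has $a_k\min(1,2^{-j}b_k)=O(2^{l-j})$, whereas $\omega(2^{-j})\ge2^{-(\chi+\varepsilon)j}$ for large $j$. Hence $v_F(j)\le(\chi+\varepsilon)j$.

Also $\sigma_F(k)\le C2^{-\eta k}$ for all $k$. So there is $j'\in[j,j/\eta+C]$ with $\lfloor v_F(j')\rfloor=j$.

Take $X$ uniform on $J$, and put $Y=F(X)$ and $Q=(X_j,Y_j)$. Theorem B, rescaled to $J$ and applied on $[j,j']$, gives

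$$H(Q)\ge M-o(j),\qquad M:=(j-l)+(j-v_F(j)).$$

On the event $X\in A$, the variable $Q$ takes at most $C2^{(s+\varepsilon)j+l}$ values. On the complement, the chain rule through $X_j$, $Y_{v(j)}$, $Y_j$, together with (2.1), gives $H_{A^c}(Q)\le\mathbb P(A^c)M+C$. Therefore

$$H(Q)\le M-\mathbb P(A)\big(M-(s+\varepsilon)j-l\big)+C\le M-\mathbb P(A)\,\varepsilon j+C.$$

Comparing the two bounds proves the claim.

Suppose now that $\Gamma$ has zero $s$-dimensional Hausdorff measure. By compactness, it has a finite cover by nonempty open sets $V$, of arbitrarily small diameters, with $\sum(\operatorname{diam}V)^s\le1$. Put

$$j_t=\lceil(1+\varepsilon/4)^t\rceil,\qquad k_t=\lceil2j_t/\eta\rceil.$$

At most $2^{sj_{t+1}}$ of the covering sets have diameter in $(2^{-j_{t+1}},2^{-j_t}]$. Let $A_t$ be the union of the level-$k_t$ intervals in $[0,1)$ over which the graph meets one of these sets. Finitely many of the $A_t$ cover $[0,1)$.

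For large $t$, the function $f$ oscillates by at most $2^{-j_t}$ on each level-$k_t$ interval. So the graph over $A_t$ meets at most $C2^{sj_{t+1}}\le2^{(s+\varepsilon)j_t}$ dyadic squares of side $2^{-j_t}$.

Choose an integer $d$ with $k_{t-d}\le\lfloor\varepsilon j_t\rfloor$ for all large $t$. If the cover is fine enough, then $A_t$ is empty unless $t$ is large. By the claim, we may thus assume that every $A_t$ has relative measure at most $1/(4d)$ in every interval of level $\lfloor\varepsilon j_t\rfloor$.

We finish with the induction used in the Lovász local lemma. Let $B_t=[0,1)\setminus\bigcup_{t'\le t}A_{t'}$. We show that $|B_t|\ge(1-\frac1{2d})|B_{t-1}|$ for all $t$. This is trivial if $A_t$ is empty. Otherwise $B_{t-d}$ is a union of intervals of level $\lfloor\varepsilon j_t\rfloor$, and the induction hypothesis gives

$$|A_t\cap B_{t-1}|\le\frac{|B_{t-d}|}{4d}\le\frac1{4d}\Big(1-\frac1{2d}\Big)^{-(d-1)}|B_{t-1}|\le\frac{|B_{t-1}|}{2d}.$$

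So every $B_t$ has positive measure, which contradicts the covering. Hence $\dim_H\Gamma\ge s$. Letting $s\uparrow2-\chi$ and using $\dim_H\le\underline{\dim}_B$ completes the proof. ∎
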